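\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Rigidity from real bounds]{Rigidity of multicritical circle maps of
bounded type from real a priori bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two $C^3$ multicritical circle maps with the same signature and a
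rotation number of bounded type are $C^{1+\alpha}$-conjugate, and that their
renormalizations approach each other geometrically fast. The exponent and the
rate depend only on bounds for the type and for the total criticality. This
contains the theorems of Gorbovickis and Yampolsky, both for analytic maps and
for $C^3$ bi-cubic maps. The proof uses only real variables. It combines the real
{\it a priori} bounds with a conservation law for cross-ratios and an elementary
inequality for the power map. The criticalities may be any real numbers $d\ge3$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The rigidity problem for circle maps with critical points}
By a theorem of Yoccoz \cite{Yoc}, a smooth circle homeomorphism with non-flat
critical points and an irrational rotation number is topologically a rotation.
Two such maps have the same {\it signature} if they are conjugate by a
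homeomorphism that matches their critical points and their criticalities. The
rigidity problem asks whether this homeomorphism is smooth. The real
{\it a priori} bounds, which go back to Herman and \'Swi\c atek, show that it is
quasisymmetric \cite{Sw,EdF,EdFG}.

The passage from quasisymmetry to smoothness has relied on holomorphic dynamics.
For analytic maps with one critical point and bounded type it was made by
de~Faria and de~Melo \cite{dFdM1,dFdM2}. Guarino and de~Melo \cite{GdM} extended
their result to $C^3$ maps; see \cite{KY,GMdM} for unbounded type, and \cite{GY1}
for criticalities close to an odd integer. Analytic maps with two cubic critical
points (bi-cubic maps) were treated by Estevez, Smania and Yampolsky \cite{ESY};
see also \cite{EG}.

The work closest to the present one is that of Gorbovickis and Yampolsky
\cite{GY2}, who proved rigidity for all analytic multicritical maps of bounded
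type. Their proof uses complex bounds, holomorphic commuting pairs, Blaschke
models, Sullivan's theorem on wandering domains and McMullen's inflexibility
theorem \cite{McM}. By a second argument, based on the hyperbolicity of
renormalization \cite{EY}, they also covered $C^3$ bi-cubic maps.

Here both results are obtained by one argument, which uses none of these tools.
The only facts about multicritical maps that we quote are the theorem of Yoccoz
and the real bounds (Theorem~\ref{th:real}). The argument does not depend on the
number of critical points or on the criticalities being integers; these two
issues are raised as problems in the survey \cite{dFG}.

\subsection{Statements of the main results}
An irrational number is of {\it type bounded by $B$} if all terms of its
continued fraction are at most $B$. The {\it total criticality} of a map is the
product of its criticalities, which may be any real numbers $d\ge3$. The
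remaining definitions are recalled in \S\ref{sec:prelim}.

\begin{theorem}[{\bf Convergence of renormalizations}]\label{th:conv}
For all $B\ge1$ and $D\ge3$ there is $\lambda=\lambda(B,D)\in(0,1)$ with the
following property. Let $f$ and $g$ be $C^3$ multicritical circle maps with the
same signature, an irrational rotation number of type bounded by $B$, and total
criticality at most $D$. Then
$$\dist_{C^0}(\cR^nf,\cR^ng)\le C(f,g)\,\lambda^n\qquad\text{for all }n\ge1.$$
\end{theorem}

\noindent
We deduce this from:

\begin{theorem}[{\bf Rigidity}]\label{th:rig}
For $f$ and $g$ as above, the conjugacy $\phi$ that matches their critical points
is a $C^{1+\alpha}$ diffeomorphism, where $\alpha=\alpha(B,D)>0$.
\end{theorem}

For analytic maps these are Theorems~1.1 and~1.2 of \cite{GY2}, and for bi-cubic
maps they are Theorems~1.3 and~1.4 there.

The plan is as follows. In \S\ref{sec:ratio} we introduce a bounded function
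$\omega(r)$ that measures how far $\phi$ is from affine at scale $r$. Our goal is
the inequality
\begin{equation}\label{eq:goal}
\sum_{r_1\le r\le r_2}\omega(r)^2\le C\big(\omega(r_1)^2+\omega(r_2)^2\big),
\end{equation}
where the sum is over dyadic scales. It forces $\omega$ to decay geometrically.

In \S\ref{sec:flux} we define a quantity $\Theta(r)$ and show that it is
$O(\omega(r)^2)$. The reason is that the rotation preserves a certain quadratic
form. In \S\ref{sec:pos} we show that, up to errors of the same size,
$\Theta(r_1)-\Theta(r_2)$ dominates the sum over the intermediate scales of the
squared nonlinearity of $\phi$ near the critical points. The key to this is
Lemma~\ref{lem:model}. In \S\ref{sec:spread} the dynamics carries the estimate to
the whole circle, and \S\ref{sec:end} completes the proofs.

Several devices are borrowed. Summing cross-ratio distortion along orbits goes
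back to \cite{Yoc,Sw}, and spreading estimates from the critical point to the
circle is the strategy of \cite{dFdM1}. The kernel $\nu_f$ of \S\ref{sec:flux}
records the change of the Liouville measure, as in \cite{Bon,Nav}. The first step
of Lemma~\ref{lem:model} is a reflection positivity argument (compare \cite{FL}).
The function $\omega$ is a frequency envelope in the sense of Tao \cite{Tao}, and
decay is derived from \eqref{eq:goal} by Widman's hole-filling trick \cite{Wid}.

\subsection{Notation}
We write $\TT=\RR/\ZZ$. For $s,t\in\TT$, the shorter arc between them is $[s,t]$
and its length is $|s-t|$. Lengths of arcs and areas of rectangles are denoted by
$|\cdot|$. A number is {\it dyadic} if it is an integer power of $2$, and all
sums over scales run over dyadic numbers.

Constants denoted by $C$ are {\it universal}: they depend only on $B$ and $D$.
Further dependence is shown by a subscript, as in $C_L$, and $C_*$ may depend on
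$f$ and $g$. A number is {\it small} if it lies below a threshold that may depend
on $f$, $g$ and the parameters fixed so far.

\section{Multicritical circle maps and their renormalizations}\label{sec:prelim}

\subsection{Signatures}
Put $P_d(x)=x|x|^{d-1}$.

\begin{definition}
A {\it multicritical circle map} is an orientation-preserving $C^3$ homeomorphism
$f$ of $\TT$ with finitely many critical points, one of them at $0$, such that
near each critical point $c$
\begin{equation}\label{eq:crit}
f(x)=f(c)+P_d(\psi(x)).
\end{equation}
Here $\psi$ is a local $C^3$ diffeomorphism with $\psi(c)=0$, and the real number
$d\ge3$ is the {\it criticality} of $c$.
\end{definition}

The rotation number $\rho$ of $f$ is always assumed irrational. By \cite{Yoc},
there is a unique orientation-preserving homeomorphism $X$ of $\TT$ with
$$X(0)=0,\qquad X(s+\rho)=f(X(s)).$$
The {\it signature} of $f$ consists of $\rho$, the set
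$\cC=X^{-1}(\operatorname{Crit}f)$, and the criticalities attached to the points
of $\cC$. This is equivalent to the definition in \cite{GY2}, because $X$ sends
Lebesgue measure to the invariant measure of $f$.

From now on $f$ and $g$ are as in Theorem~\ref{th:conv}, and $Y$ denotes the
analogue of $X$ for $g$. Thus $\phi=Y\circ X^{-1}$.

\subsection{Renormalization}
Let $q_n$ be the denominators of the convergents of $\rho$, and let
$I_n=[0,f^{q_n}(0)]$. The renormalization $\cR^nf$ is the pair of maps
$(f^{q_{n+1}}|I_n,\,f^{q_n}|I_{n+1})$, lifted to $\RR$ and rescaled linearly.

Let $N_f$ be the M\"obius map that sends $f^{q_{n+1}}(0),0,f^{q_n}(0)$ to
$-1,0,1$. Conjugating the pair by $N_f$ gives a map of $[-1,1]$ with two
branches, the {\it normalized pair}. The distance $\dist_{C^0}(\cR^nf,\cR^ng)$ is
the larger of two numbers: the uniform distance between the normalized pairs, and
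the difference between the ratios $|I_n|/|I_{n+1}|$ for $f$ and for $g$.

\subsection{Dynamical partitions and real {\it a priori} bounds}
The arcs $f^j(I_n)$, $0\le j<q_{n+1}$, and $f^j(I_{n+1})$, $0\le j<q_n$, are the
atoms of the $n$-th {\it dynamical partition} of $\TT$.

\begin{theorem}[{\cite[Theorem A]{EdFG}}]\label{th:real}
There is $C>1$, depending only on bounds for the number of critical points of $f$
and for their criticalities, such that for all $n\ge n_0(f)$ any two adjacent
atoms $I,J$ of the $n$-th dynamical partition satisfy $|I|\le C|J|$.
\end{theorem}

We use this only through the following consequence.

\begin{lemma}\label{lem:qs}
There is a universal $\gamma\in(0,1)$ such that for all arcs $I\subset J$ with
$|J|$ small,
\begin{equation}\label{eq:qs}
\frac1C\left(\frac{|I|}{|J|}\right)^{1/\gamma}\le\frac{|X(I)|}{|X(J)|}
\le C\left(\frac{|I|}{|J|}\right)^{\gamma}.
\end{equation}
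The same holds for $Y$. In particular, $X^{\pm1}$ and $Y^{\pm1}$ are
$\gamma$-H\"older.
\end{lemma}

\begin{proof}
The $X$-preimages of the atoms of level $n$ have lengths $\dist(q_n\rho,\ZZ)$ and
$\dist(q_{n+1}\rho,\ZZ)$, whose ratio is at most $B+1$. So, given two adjacent
arcs of the same small length, there is a level at which each of them contains
such a preimage, while their union meets at most $C$ preimages. By
Theorem~\ref{th:real}, the $X$-images of the two arcs have lengths within a
universal factor of each other. Repeated bisection of $J$ now gives
\eqref{eq:qs}.
\end{proof}

\subsection{Coordinates near the critical points}

\begin{lemma}\label{lem:norm}
After a $C^3$ conjugacy that fixes the critical points, \eqref{eq:crit} holds
with $\psi(x)=x-c$ at every critical point.
\end{lemma}

\begin{proof}
We choose a local coordinate $\psi_p$, vanishing at $p$, at each critical point
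or critical value $p$. If $p$ is not a critical point, take $\psi_p(x)=x-p$.
Since $f$ has no periodic points, we can then work backwards and put
$\psi_c=P_d^{-1}\circ\psi_{f(c)}\circ f$.

To see that $\psi_c$ is a $C^3$ diffeomorphism, write
$\psi_{f(c)}(f(c)+t)=t\,q(t)^d$. The function $q$ is positive and $C^2$. It is
$C^3$ for $t\ne0$, with $q'''(t)=O(1/|t|)$. Hence $x\,q(P_d(x))$ is $C^3$: the
only term of its third derivative that involves $q'''$ is $O(|x|^{2d-2})$. Now
$\psi_c=\psi\cdot q(P_d(\psi))$. Finally, extend the finitely many germs
$p+\psi_p$ to a $C^3$ diffeomorphism of $\TT$.
\end{proof}

Such a conjugacy does not affect Theorem~\ref{th:rig}. Until that theorem is
proved, we assume that $f$ and $g$ are both normalized in this way.

When working near a point $c\in\cC$, we write $s$ in place of $c+s$ and put
$$x(s)=X(c+s)-X(c),\qquad y(s)=Y(c+s)-Y(c).$$
In the coordinates $x$ and $y$, the maps $f$ and $g$ both equal $P=P_d$ up to an
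additive constant. By \eqref{eq:qs} there is a universal integer $A\ge1$ such
that $|x(-Ar)|\ge x(r)$ and $|y(-Ar)|\ge y(r)$ for small $r>0$.

\section{Distortion of ratios by the conjugacy}\label{sec:ratio}

Fix an even function $\langle\cdot\rangle$ on $\TT$ that is smooth and positive
away from $0$, with $\langle t\rangle=|t|$ near $0$. For $s\ne t$ put
$$u(s,t)=\log\frac{\langle Y(s)-Y(t)\rangle}{\langle X(s)-X(t)\rangle}.$$
For a short arc $I=[s,t]$ we write $u(I)=u(s,t)=\log(|Y(I)|/|X(I)|)$. By
Lemma~\ref{lem:qs},
\begin{equation}\label{eq:log}
|u(s,t)|\le C_*\big(1+\big|\log|s-t|\big|\big).
\end{equation}

For small $r$, let $\Delta(r)$ be the supremum of $|u(I)-u(I')|$ over all arcs
$I,I'$ of length at least $r$ that lie in a common arc of length $2r$. For larger
$r$, put $\Delta(r)=0$. By \eqref{eq:qs}, $\Delta\le C$. Set $\eps=\gamma/20$,
and for $0<r\le1$ define
$$\omega(r)=\max\Big\{r^\eps,\ \sup_{r'\text{ dyadic}}\Delta(r')
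\min(r/r',r'/r)^\eps\Big\}.$$
Then $\Delta\le\omega$ on dyadic numbers, and
\begin{equation}\label{eq:env}
r^\eps\le\omega(r)\le C,\qquad \omega(r')\le\max(r/r',r'/r)^\eps\,\omega(r).
\end{equation}

\begin{lemma}\label{lem:ratio}
Let $I\subset J$ be arcs with $|J|$ small, let $|I|\le r\le|J|$, and let $h$ be
small.
\begin{enumerate}
\item[(a)] $|u(I)-u(J)|\le C(|J|/|I|)^\eps\,\omega(r)$.
\item[(b)] The ratios $p=|X(I)|/|X(J)|$ and $q=|Y(I)|/|Y(J)|$ satisfy
$$|p-q|\le C(|I|/|J|)^{\gamma/2}\omega(r).$$
\item[(c)] If $|t-t'|\le h\le|s-t|/2$, then
$$|u(s,t)-u(s,t')|\le C(h/|s-t|)^{\gamma/2}\omega(h).$$
\item[(d)] Let $Q\subset\TT^2$ be a square of side $h$, and let
$\ell(Q)=\min_Q|s-t|$. There is a number $u_Q$ such that
$$\Big(\frac1{|Q|}\int_Q|u-u_Q|^2\Big)^{1/2}
\le C\big(1+\ell(Q)/h\big)^{-\gamma/2}\omega(h).$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Join $I$ to $J$ by nested arcs of all intermediate dyadic lengths. This
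bounds the difference by the sum of $\Delta(r')$ over $|I|/2\le r'\le|J|$. Now
use \eqref{eq:env}.

(b) Use $|p-q|\le\max(p,q)\,|\log(p/q)|$, together with (a) and \eqref{eq:qs}.

(c) If $|s-t|$ is small, apply (b) with $r=h$, $I=[t,t']$, and $J$ the longer of
$[s,t]$ and $[s,t']$. The left side is $|\log(1-p)-\log(1-q)|$, and both $1-p$
and $1-q$ are at least $1/C$ by \eqref{eq:qs}. Otherwise the left side is at most
$C_*h^\gamma$, which is below $h^{\gamma/2}\omega(h)$ for small $h$.

(d) If $\ell(Q)\ge2h$, use (c) in each variable. Otherwise all arcs $[s,t]$ with
$(s,t)\in Q$ lie in one arc $J$ of length $4h$. Then (a) gives
$|u(s,t)-u(J)|\le C(h/|s-t|)^\eps\omega(h)$, and we square and integrate.
\end{proof}

\section{A conservation law for cross-ratios}\label{sec:flux}

Let $T(s,t)=(s+\rho,t+\rho)$, and put
$$v=u+u\circ T,\qquad w=u-u\circ T.$$
The estimate \eqref{eq:log} and Lemma~\ref{lem:ratio}(d) hold for $v$ and $w$ as
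well. For a function $F$ and a rectangle $S=[s,s']\times[t,t']$ with positively
oriented sides, write
$$F[S]=F(s',t')-F(s',t)-F(s,t')+F(s,t).$$
Thus $u[S]$ is the logarithm of the distortion of a cross-ratio by $\phi$.

Let $S_r(z)$ be the square of side $r$ centered at $z\in\TT^2$. The bilinear form
$\int F_1(z)\,F_2[S_r(z)]\dd z$ on $L^2(\TT^2)$ is symmetric and invariant under
$T$. Evaluating it on $u+u\circ T$ and $u-u\circ T$ gives the conservation law
\begin{equation}\label{eq:cons}
\int_{\TT^2}v(z)\,w[S_r(z)]\dd z=0\qquad\text{for every }r.
\end{equation}

To use it, we express $w$ through $f$ and $g$. Put
$$\Lambda_f(x,x')=\log\frac{\langle f(x)-f(x')\rangle}{\langle x-x'\rangle},
\qquad \nu_f=\partial_x\partial_{x'}\Lambda_f.$$
Then $w(s,t)=\Lambda_f(X(s),X(t))-\Lambda_g(Y(s),Y(t))$. Since $f$ is $C^3$, the
function $\Lambda_f$ extends in a $C^2$ manner across the diagonal, except at the
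critical points.

Call the points $(c,c)$, $c\in\cC$, {\it singular}. Let $|z|$ be the distance, in
the maximum norm, from $z\in\TT^2$ to the nearest singular point. In the local
coordinates at a singular point, both $\nu_f$ and $\nu_g$ equal
$$\nu(x,x')=\frac{P'(x)P'(x')}{(P(x)-P(x'))^2}-\frac1{(x-x')^2}.$$
This function is homogeneous of degree $-2$, and it is $C^1$ away from the
origin.

Fix a smooth even function $\beta$, non-increasing on $[0,\infty)$, equal to $1$
on $[0,1/2]$ and to $0$ on $[1,\infty)$. For small $r$, let $\nu_f^r$ be obtained
from $\nu_f$ by multiplying it, near each singular point, by
$$1-\beta\big(x/x(r)\big)\,\beta\big(x'/x(r)\big).$$
Define $\nu_g^r$ in the same way, using $y(r)$. Writing $X(S)$ for
$(X\times X)(S)$, define a finite signed measure $\sigma_r$ on $\TT^2$ and a
number $\Theta(r)$ by
$$\sigma_r(S)=\iint_{X(S)}\nu_f^r-\iint_{Y(S)}\nu_g^r,\qquad
\Theta(r)=\int v\dd\sigma_r.$$
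The last integral converges by \eqref{eq:log} and Lemma~\ref{lem:qs}. Note that
\begin{equation}\label{eq:agree}
\sigma_r(S)=w[S]\qquad\text{for rectangles }S\subset\{|z|\ge Ar\}.
\end{equation}

The goal of this section is the following estimate.

\begin{proposition}\label{prop:flux}
For small dyadic $r$ we have $|\Theta(r)|\le C\omega(r)^2$.
\end{proposition}

We first estimate the measure of a single rectangle.

\begin{lemma}\label{lem:box}
There is a small dyadic $R_0$ with the following properties. If $R\le R_0$ and
$S\subset\{|z|\le10AR\}$ is a rectangle with shorter side $h$, then
$$|\sigma_R(S)|\le C(R/h)^\eps\omega(R)\,\mu_R(S),\quad\text{where}\quad
\mu_R(S)=\frac{|x(S)|}{x(R)^2}+\frac{|y(S)|}{y(R)^2}.$$
If $S\subset\{|z|\ge R_0\}$ is a rectangle, then
$|w[S]|\le C_*(|X(S)|+|Y(S)|)$.
\end{lemma}

\begin{proof}
Put $\hat x=x/x(R)$ and $\hat y=y/y(R)$. By homogeneity,
$$\sigma_R(S)=\iint_{\hat x(S)}\hat\nu-\iint_{\hat y(S)}\hat\nu,\qquad
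\hat\nu(x,x')=(1-\beta(x)\beta(x'))\,\nu(x,x').$$
The function $\hat\nu$ is bounded and Lipschitz on $\RR^2$. Each integral is the
area of a rectangle times the mean of $\hat\nu$ over it.

By Lemma~\ref{lem:ratio}(a), the logarithms of the two areas differ by at most
$C(R/h)^\eps\omega(R)$. So the areas differ by at most this number times
$\mu_R(S)$.

For $|s|\le10AR$, the same lemma gives
$|\log(\hat y(s)/\hat x(s))|\le C(R/|s|)^\eps\omega(R)$, while $|\hat x(s)|$ and
$|\hat y(s)|$ are at most $C(|s|/R)^\gamma$. Hence
$|\hat x(s)-\hat y(s)|\le C\omega(R)$. Parametrizing both rectangles affinely by
the unit square, we see that the two means differ by at most $C\omega(R)$. This
proves the first claim. The second holds because $\nu_f$ and $\nu_g$ are bounded
away from the singular points.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flux}]
Let $v_h(z)$ be the mean of $v$ over $S_h(z)$. By Fubini's theorem,
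$$\int v_h\dd\sigma_r=h^{-2}\int v(z)\,\sigma_r(S_h(z))\dd z.$$
The functions $v_h$ satisfy \eqref{eq:log} uniformly in $h$, and they tend to $v$
off the diagonal. By dominated convergence,
$$\Theta(r)=\int v_r\dd\sigma_r+\sum_{h<r}\int(v_h-v_{2h})\dd\sigma_r.$$

\smallskip\noindent{\it The first term.}
Put $\tau(S)=\sigma_r(S)-w[S]$. By \eqref{eq:cons}, the first term equals
$$r^{-2}\int v(z)\,\tau(S_r(z))\dd z.$$
By \eqref{eq:agree}, only the squares $Q=\{|z|\le2Ar\}$ around the singular
points contribute. We claim that $\int_Q\tau(S_r(z))\dd z=0$ for each of them.

Let $\Lambda(x,x')=\log\frac{P(x)-P(x')}{x-x'}$. Since
$\hat\nu=\partial_x\partial_{x'}\Lambda$ outside $(-1,1)^2$, the number
$\iint_U\hat\nu-\Lambda[U]$ is the same for all rectangles $U\supset[-1,1]^2$.
Rescaling changes $\Lambda$ only by a constant. Hence $\tau(S)$ is the difference
of these numbers for $U=x(S)/x(r)$ and $U=y(S)/y(r)$, and so $\tau$ vanishes on
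every small rectangle $S$ containing $[-Ar,Ar]^2$. For $z\in[0,r]^2$, the squares
$S_r(z+rk)$ with $k\in\ZZ^2\cap[-3A,3A]^2$ tile such a rectangle. Summing over
$k$ and integrating over $z$ proves the claim.

We may therefore subtract a constant from $v$ on $Q$. By
Lemma~\ref{lem:ratio}(d), the root mean squares on $Q$ of $v-v_Q$ and of
$w[S_r(z)]$ are at most $C\omega(r)$. By Lemma~\ref{lem:box},
$|\sigma_r(S_r(z))|\le C\omega(r)$. The Cauchy--Schwarz inequality now bounds the
first term by $C\omega(r)^2$.

\smallskip\noindent{\it The remaining terms.}
Fix $h<r$, and let $\bar v(z)$ be the average of $v$ over the four corners of
$S_h(z)$. Then $v_{2h}=(\bar v)_h$, so
\begin{equation}\label{eq:level}
\int(v_h-v_{2h})\dd\sigma_r=h^{-2}\int(v-\bar v)(z)\,\sigma_r(S_h(z))\dd z.
\end{equation}
Divide $\TT^2$ into the zone $Z_r=\{|z|\le4Ar\}$, the zones
$Z_R=\{2AR<|z|\le4AR\}$ with dyadic $r<R\le R_0$, and the rest. For $z\in Z_R$ we
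have $\sigma_r(S_h(z))=\sigma_R(S_h(z))$, by \eqref{eq:agree}.

Tile $\TT^2$ by squares $Q$ of side $h$, and let $2Q$ be the concentric squares
of side $2h$. By Lemmas~\ref{lem:ratio}(d) and~\ref{lem:box}, the contribution of
$Z_R$ to \eqref{eq:level} is at most
$$C(R/h)^\eps\omega(R)\,\omega(h)\sum_{Q\cap Z_R\ne\varnothing}
\big(1+\ell(2Q)/h\big)^{-\gamma/2}\mu_R(2Q)$$
in absolute value. The squares $2Q$ in this sum have bounded overlap. By
\eqref{eq:qs}, their total $\mu_R$-measure is at most $C$, and those with
$\ell(2Q)\le\sqrt{hR}$ have total measure at most $C(h/R)^{\gamma/2}$. So the sum
is at most $C(h/R)^{\gamma/4}=C(h/R)^{5\eps}$.

By \eqref{eq:env}, $\omega(R)\omega(h)\le(R/h)^\eps\omega(r)^2$. Hence $Z_R$
contributes at most $C(h/R)^{3\eps}\omega(r)^2$. Summing over all $h<r\le R$
gives $C\omega(r)^2$.

The same computation, with the second claim of Lemma~\ref{lem:box}, bounds the
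contribution of the rest of $\TT^2$ by $C_*h^{5\eps}$. The sum over $h<r$ is at
most $C_*r^{5\eps}$, which is below $r^{2\eps}\le\omega(r)^2$ for small $r$.
\end{proof}

\section{Critical points contribute with a definite sign}\label{sec:pos}

Near a point $c\in\cC$ we use the logarithmic coordinates
$$\xi(s)=\tfrac12\log|x(s)|,\qquad\eta(s)=\tfrac12\log|y(s)|,\qquad
\delta(s)=\eta(s)-\xi(s)=\tfrac12u([0,s]).$$
By \eqref{eq:qs}, $\xi$ and $\eta$ change by at most $C$ when $s$ is doubled. The
conjugacy is linear on one side of the critical point exactly when $\delta$ is
constant there. For $L\ge2$ we measure the failure of this at scale $r$ by
$$e_L(r)=\sum_{c\in\cC}\sum_{\pm}\ \iint_{s,t\in\pm[r/L,Lr]}
(\delta(s)-\delta(t))^2\,|\mathrm d\xi(s)|\,|\mathrm d\xi(t)|.$$
In this section we prove:

\begin{proposition}\label{prop:energy}
For every $L\ge2$ and all small dyadic $r_1\le r_2$,
$$\sum_{r_1\le r\le r_2}e_L(r)\le C_L\big(\omega(r_1)^2+\omega(r_2)^2\big).$$
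\end{proposition}

\subsection{An inequality for the power map}
On the side $i\in\{+,-\}$ of $c$, regard $\eta$ and $\delta$ as functions
$\eta_i(\xi)$ and $\delta_i(\xi)$. Extend $\eta_\pm$ in any way to increasing
homeomorphisms of $\RR$; the extensions will play no role. Put
\begin{align*}
\Phi_+(a)&=\log(\sinh a\,\sinh da),&
k_+(a)&=\frac{d^2}{\sinh^2da}-\frac1{\sinh^2a},\\
\Phi_-(a)&=\log(\cosh a\,\cosh da),&
k_-(a)&=\frac{d^2}{\cosh^2da}-\frac1{\cosh^2a}.
\end{align*}
The functions $k_\pm$ are smooth, even and $O(e^{-2|a|})$, and
$\int_\RR k_\pm=\mp2(d-1)$.

Let $x=ie^{2\xi}$ and $x'=je^{2\xi'}$, where $i,j$ are signs, and put
$a=\xi-\xi'$. Then $|x-x'|$ equals $2e^{\xi+\xi'}|\sinh a|$ if $i=j$, and
$2e^{\xi+\xi'}\cosh a$ if $i\ne j$. The map $P$ multiplies $\xi$ and $\xi'$ by
$d$. Writing $ij$ for the product of the signs, we obtain
\begin{align*}
\nu(x,x')\,|\mathrm dx|\,|\mathrm dx'|&=k_{ij}(a)\dd\xi\dd\xi',\\
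v&=(1+d)\big(\delta_i(\xi)+\delta_j(\xi')\big)+\Phi_{ij}(b_{i,j})-\Phi_{ij}(a),
\end{align*}
where $b_{i,j}=\eta_i(\xi)-\eta_j(\xi')=a+\delta_i(\xi)-\delta_j(\xi')$.

We separate the part of $v$ that is linear in $\delta$. Introduce the Taylor
remainders
$$E_\pm(a,b)=\Phi_\pm(b)-\Phi_\pm(a)-\Phi_\pm'(a)(b-a).$$
Summing over the four quadrants gives
\begin{equation}\label{eq:split}
\sum_{i,j}k_{ij}(a)\,v=\sum_i\big(G(a)\delta_i(\xi)+G(-a)\delta_i(\xi')\big)
+\cB(\xi,\xi'),
\end{equation}
where
$$G=\sum_\pm k_\pm\cdot(1+d+\Phi_\pm'),\qquad
\cB(\xi,\xi')=\sum_{i,j}k_{ij}(a)\,E_{ij}(a,b_{i,j}).$$

Since $\sinh da>d\sinh a$ for $a>0$, and $k_+(0)=(1-d^2)/3$, we have $k_+<0$
everywhere. The identity $\sinh^{-2}a-\cosh^{-2}a=4\sinh^{-2}2a$ gives
$k_-(a)-k_+(a)=-4k_+(2a)>0$. Hence the continuous function
$$k_0=\min(-k_+,\ k_--k_+)$$
is strictly positive.

\begin{lemma}[{\bf Positivity}]\label{lem:model}
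For every continuous $\zeta\ge0$ with compact support,
$$\iint\zeta(\xi)\zeta(\xi')\,\cB\dd\xi\dd\xi'\ \ge\
\sum_i\iint\zeta(\xi)\zeta(\xi')\,k_0(a)\,|E_+(a,b_{i,i})|\dd\xi\dd\xi'.$$
\end{lemma}

\begin{proof}
We first replace $b_{i,-i}$ by $b_{i,i}$ in the terms with $i\ne j$. Since
$b_{+,-}+b_{-,+}=b_{+,+}+b_{-,-}$, the linear parts of $E_-$ cancel, and
\begin{multline*}
\cB-\sum_i\big(k_+(a)E_+(a,b_{i,i})+k_-(a)E_-(a,b_{i,i})\big)\\
=k_-(a)\sum_i\big(\Phi_-(b_{i,-i})-\Phi_-(b_{i,i})\big)\\
=k_-(a)\int_{\eta_-(\xi)}^{\eta_+(\xi)}\int_{\eta_-(\xi')}^{\eta_+(\xi')}
\Phi_-''(p-p')\dd p'\dd p.
\end{multline*}
Multiply this by $\zeta(\xi)\zeta(\xi')$ and integrate. The result is
$$\int_{\RR^4}\chi(\xi,p)\,\chi(\xi',p')\,k_-(\xi-\xi')\,\Phi_-''(p-p'),$$
where $\chi(\xi,p)=\zeta(\xi)(\one_{p<\eta_+(\xi)}-\one_{p<\eta_-(\xi)})$ is
bounded and has compact support.

The Fourier transform of $d^2/\cosh^2da$ at the frequency $t$ is
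$\pi t/\sinh(\pi t/(2d))$. It is positive, and it increases with $d$. Therefore
both $k_-$ and $\Phi_-''(a)=\cosh^{-2}a+d^2\cosh^{-2}da$ have positive Fourier
transforms. By Plancherel's theorem, the integral over $\RR^4$ is non-negative.

It remains to estimate the terms with $b=b_{i,i}$. Since $\eta_i$ is increasing,
$a$ and $b$ have the same sign. Between them,
$$0<\Phi_-''(p)<\sinh^{-2}p+d^2\sinh^{-2}dp=-\Phi_+''(p).$$
Taylor's formula gives $0\le E_-(a,b)\le-E_+(a,b)$. Hence
$$k_+E_++k_-E_-\ge\big(-k_++\min(k_-,0)\big)|E_+|=k_0\,|E_+|,$$
which completes the proof.
\end{proof}

\subsection{The linear terms}
Put $\beta_0(\xi)=\beta(e^{2\xi})$ and
$$H(\xi)=2\beta_0(\xi)\ \mathrm{p.v.}\!\int G(\xi-\xi')\,\beta_0(\xi')\dd\xi'.$$
The function $G$ is smooth except for a simple pole at $0$, and $G$ and $G'$ are
$O(e^{-2|a|})$ at infinity. Its principal value integral is zero, because
$k_\pm\Phi_\pm'$ are odd and $\int(k_++k_-)=0$. So we may replace $\beta_0(\xi')$
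by $\beta_0(\xi')-1$, which vanishes for $\xi'\le-1$. It follows that $H$ is
smooth, vanishes for $\xi\ge0$, and satisfies
$|H(\xi)|+|H'(\xi)|\le Ce^{2\xi}$.

\begin{lemma}\label{lem:linear}
For small $r$, and on each side of $c$,
$$\Big|\int\delta\cdot H(\xi-\xi(r))\dd\xi-\int\delta\cdot H(\eta-\eta(r))\dd\eta
\Big|\le C\omega(r)^2.$$
\end{lemma}

\begin{proof}
Adding a constant to $\delta$ changes both integrals by the same amount. We may
therefore shift $\xi$ and $\eta$ so that $\xi(r)=\eta(r)=0$. Then
$2\delta(s)=u([0,s])-u([0,r])$.

Consider the function $\one_{q<\eta_i(p)}-\one_{q<p}$. Its integral in $q$ is the
value of $\delta$ at $\xi=p$, and its integral in $p$ is the value of $\delta$ at
$\eta=q$. By Fubini's theorem, the difference in the statement equals
$$\int\Big(\int_\xi^{\eta_i(\xi)}\big(H(\xi)-H(q)\big)\dd q\Big)\dd\xi.$$
For $|s|\ge Ar$ we have $\xi,\eta\ge0$, so the inner integral vanishes. For
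$|s|<Ar$, by \eqref{eq:qs} and Lemma~\ref{lem:ratio}(a), its absolute value is at
most
$$C\delta^2e^{2\max(\xi,\eta)}\le C(|s|/r)^{\gamma-2\eps}\omega(r)^2.$$
Each dyadic range of $|s|$ has $\xi$-length at most $C$. Summing over these
ranges proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
For $n=1,2$ put $\beta_n(\xi)=\beta_0(\xi-\xi(r_n))$, and let
$\zeta=\beta_2-\beta_1\ge0$. Near $(c,c)$ we have
$\nu_f^{r_1}-\nu_f^{r_2}=W\nu$, where
\begin{align*}
W&=\beta_2(\xi)\beta_2(\xi')-\beta_1(\xi)\beta_1(\xi')\\
&=\zeta(\xi)\zeta(\xi')+\zeta(\xi)\beta_1(\xi')+\beta_1(\xi)\zeta(\xi').
\end{align*}
Hence
$$\Theta(r_1)-\Theta(r_2)=\sum_{c\in\cC}(F_c+F_c^*),$$
where $F_c$ is the integral of \eqref{eq:split} against $W\dd\xi\dd\xi'$, and
$F_c^*$ is the same quantity with $f$ and $g$ interchanged. Note that the
interchange reverses the signs of $v$ and $\delta$.

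On the support of $W$, the number $\max(\xi,\xi')$ stays in a bounded interval.
The functions $\delta_i$ grow at most linearly at $-\infty$. Also,
$(\delta_i(\xi)-\delta_i(\xi'))/a$ is locally integrable, because $\eta_i$ is
monotone. So the linear part of \eqref{eq:split} and $\cB$ are each integrable
against $W$.

In the linear part, remove a strip $|a|<\theta$, use the symmetry of $W$, and let
$\theta\to0$. Its contribution to $F_c$ becomes
$$\sum_i\int\delta_i(\xi)\big(H(\xi-\xi(r_2))-H(\xi-\xi(r_1))\big)\dd\xi.$$
By Lemma~\ref{lem:linear}, this cancels the corresponding contribution to
$F_c^*$, up to an error $C(\omega(r_1)^2+\omega(r_2)^2)$.

Next we integrate $\cB$ against $\zeta(\xi)\beta_1(\xi')$. The terms $k_+E_+$ are
non-negative. For the others, write $\xi=\xi(s)$ and $\xi'=\xi(t)$. On the
support of the weight, $|s|\ge r_1/C$ and $|t|\le Cr_1$. There \eqref{eq:qs} and
Lemma~\ref{lem:ratio}(a) give
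$$|k_-E_-|\le C\,\frac{|x(t)|}{|x(s)|}\,(\delta(s)-\delta(t))^2
\le C\,|t/s|^{\gamma-2\eps}\omega(r_1)^2.$$
Summing over the dyadic ranges of $|s|$ and $|t|$, we see that this integral is
at least $-C\omega(r_1)^2$. The weight $\beta_1(\xi)\zeta(\xi')$ is handled
symmetrically.

To the weight $\zeta(\xi)\zeta(\xi')$ we apply Lemma~\ref{lem:model}. We treat
$F_c^*$ in the same way and discard its non-negative main term. Together with
Proposition~\ref{prop:flux}, this gives
\begin{equation}\label{eq:main}
\sum_{c,\,i}\iint\zeta(\xi)\zeta(\xi')\,k_0(a)\,|E_+(a,b_{i,i})|\dd\xi\dd\xi'
\le C\big(\omega(r_1)^2+\omega(r_2)^2\big).
\end{equation}

Apply \eqref{eq:main} with $r_1/K$ and $Kr_2$ in place of $r_1$ and $r_2$. By
\eqref{eq:qs} we can choose a dyadic $K\le C_L$ so large that $\zeta(\xi(s))=1$
for $r_1/L\le|s|\le Lr_2$. By \eqref{eq:env}, the right side grows by a factor of
at most $C_L$.

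If $s,t\in\pm[r/L,Lr]$, then $|a|$ and $|b_{i,i}|$ are at most $C_L$. In this
range $k_0$ and $|\Phi_+''|$ are at least $1/C_L$, so
$$(\delta(s)-\delta(t))^2=(b_{i,i}-a)^2\le C_L\,k_0(a)\,|E_+(a,b_{i,i})|.$$
Each pair $(s,t)$ occurs in $e_L(r)$ for at most $C_L$ dyadic values of $r$. The
proposition follows.
\end{proof}

\section{From the critical points to the whole circle}\label{sec:spread}

We now show that $e_L$ controls the distortion of ratios everywhere.

\begin{proposition}\label{prop:spread}
For every $\kappa>0$ there is $L=L(\kappa,B,D)$ such that for all small dyadic
$r$,
$$\Delta(r)\le\kappa\,\omega(r)+C_\kappa\sqrt{e_L(r)}.$$
\end{proposition}

The first step is to move a given arc close to a critical point.

\begin{lemma}\label{lem:move}
Let $M\ge10$, let $r$ be small, and let $J$ be an arc of length $2r$. There is
$m\ge0$ such that $J+m\rho$ lies within distance $2Mr$ of a point of $\cC$, and
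for every arc $I\subset J$,
$$\big|\big(u(I)-u(J)\big)-\big(u(I+m\rho)-u(J+m\rho)\big)\big|
\le CM^{-\gamma/2}\omega(r).$$
\end{lemma}

\begin{proof}
Let $\hat J$ be the arc of length $Mr$ concentric with $J$, and put
$\hat J_j=\hat J+j\rho$. Let $m$ be the first time at which the center of
$\hat J_m$ is within distance $Mr$ of $\cC$. Since $\rho$ is of bounded type, any
$n$ consecutive points of an orbit of the rotation are $C/n$-dense and
$1/(Cn)$-separated. Hence $m\le C/(Mr)$, and the arcs $\hat J_j$ with $j<m$ cover
each point at most $C$ times.

Let $\hat s$ be an endpoint of $\hat J$. Take distinct points $s,t,t'\in J$, and
put $S=[s,\hat s]\times[t,t']$. Then
$$u[S]-u[T^mS]=\sum_{j<m}w[T^jS].$$

Fix a dyadic $R\le R_0$. Consider the times $j<m$ at which the distance from the
center of $\hat J_j$ to $\cC$ lies in $(2AR,4AR]$. This distance exceeds $Mr$, so
$R>Mr/(4A)$ and $T^jS\subset\{AR\le|z|\le6AR\}$. We apply \eqref{eq:agree} and
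Lemma~\ref{lem:box} with $h=|t-t'|\le2r$, and use \eqref{eq:qs} on the short side
of $T^jS$. This gives
$$|w[T^jS]|\le C(r/R)^{\gamma-\eps}\omega(R)
\left(\frac{|x(\hat J_j)|}{x(R)}+\frac{|y(\hat J_j)|}{y(R)}\right).$$
By bounded overlap and \eqref{eq:env}, the sum over these times is at most
$C(r/R)^{\gamma/2}\omega(r)$. Summing over $R$ gives $CM^{-\gamma/2}\omega(r)$.
By the second claim of Lemma~\ref{lem:box}, the remaining times contribute at
most $C_*r^\gamma$, which is smaller still when $r$ is small.

By Lemma~\ref{lem:ratio}(c), $|u(\hat s,t)-u(\hat s,t')|\le
CM^{-\gamma/2}\omega(r)$, and the same holds after translation by $m\rho$. So
this translation changes $u(s,t)-u(s,t')$ by at most $CM^{-\gamma/2}\omega(r)$.
To finish, pass from $I$ to $J$ by moving one endpoint at a time.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spread}]
Let $M\ge10$ and $L\ge2M$. Let $\theta$ be the largest oscillation of $\delta$ on
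an arc $\pm[r/L,Lr]$, over all $c\in\cC$ and both signs.

Fix $c$. Put $\lambda_\pm=y(\pm r)/x(\pm r)$, and let $\bar y(s)=\lambda_\pm x(s)$
for $\pm s\ge0$. Then
$$|y(s)-\bar y(s)|\le C_M\big(\theta+L^{-\gamma/2}\omega(r)\big)\,y(r)
\qquad\text{for }|s|\le2Mr.$$
Indeed, for $|s|\ge r/L$ we have $|\log(y(s)/\bar y(s))|\le2\theta$, and both
$|y(s)|$ and $|\bar y(s)|$ are at most $C_My(r)$. For $|s|<r/L$ apply
Lemma~\ref{lem:ratio}(b) to $[0,s]\subset[0,\pm r]$.

Let $I\subset[-2Mr,2Mr]$ be an arc of length at least $r$. Both $|y(I)|$ and
$|\bar y(I)|$ are at least $y(r)/C_M$, and $|\bar y(I)|/|x(I)|$ lies between
$\lambda_-$ and $\lambda_+$. So $u(I)$ is within
$C_M(\theta+L^{-\gamma/2}\omega(r))$ of the interval with endpoints
$\log\lambda_\pm$.

This interval has length at most $\Delta(r)/3$. Indeed, the values of $u$ on the
two arcs of length $r$ that meet at $c+\rho$ are $d\log\lambda_\pm$, and $d\ge3$.
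Combining these facts with Lemma~\ref{lem:move}, we get
\begin{equation}\label{eq:third}
\Delta(r)\le\tfrac13\Delta(r)+CM^{-\gamma/2}\omega(r)
+C_M\big(\theta+L^{-\gamma/2}\omega(r)\big).
\end{equation}

It remains to bound $\theta$. Let $K\ge2L$, and take two points of an arc
$\pm[r/L,Lr]$ at which the values of $\delta$ differ by $\theta$. Enclose each of
them in a subarc of length $r/K$. By Lemma~\ref{lem:ratio}(c) and
\eqref{eq:env}, $\delta$ varies on each subarc by at most
$C_LK^{-\gamma/4}\omega(r)$. By \eqref{eq:qs}, each subarc has $\xi$-length at
least $1/C_K$. Integrating $(\delta(s)-\delta(t))^2$ over the product of the two
subarcs, we find
$$\theta\le C_LK^{-\gamma/4}\omega(r)+C_K\sqrt{e_L(r)}.$$
Substitute this into \eqref{eq:third}, and choose first $M$, then $L$, and then
$K$ large in terms of $\kappa$, $B$ and $D$.
\end{proof}

\section{Proof of Theorems \ref{th:conv} and \ref{th:rig}}\label{sec:end}

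\begin{proof}[Proof of Theorem~\ref{th:rig}]
Let $r_1\le r\le r_2$ be small and dyadic. By the definition of $\omega$,
\begin{multline*}
\omega(r)^2\le(r_1/r)^{2\eps}\omega(r_1)^2+(r/r_2)^{2\eps}\omega(r_2)^2\\
+\sum_{r_1\le r'\le r_2}\min(r/r',r'/r)^{2\eps}\Delta(r')^2.
\end{multline*}
Sum this over $r$, and apply Propositions~\ref{prop:spread}
and~\ref{prop:energy}. We obtain
$$\sum_{r_1\le r\le r_2}\omega(r)^2\le C\kappa^2\sum_{r_1\le r\le r_2}\omega(r)^2
+C_\kappa\big(\omega(r_1)^2+\omega(r_2)^2\big).$$
Choosing a universal $\kappa$ with $C\kappa^2\le1/2$ gives \eqref{eq:goal}, with
a universal constant.

Since $\omega$ is bounded, \eqref{eq:goal} shows that
$\Sigma(r)=\sum_{r'\le r}\omega(r')^2$ is finite. In particular
$\omega(r_1)\to0$ as $r_1\to0$. Passing to this limit in \eqref{eq:goal}, we get
$$\Sigma(r)\le C\omega(r)^2=C\big(\Sigma(r)-\Sigma(r/2)\big)$$
for small dyadic $r$. Thus $\Sigma(r/2)\le(1-1/C)\Sigma(r)$, and so
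$\Delta(r)\le C_*r^{\alpha_0}$ for dyadic $r$, with a universal $\alpha_0>0$.

The chain of arcs used in Lemma~\ref{lem:ratio}(a) now gives
$$|u(I)-u(J)|\le C_*|J|^{\alpha_0}\qquad\text{for all short arcs }I\subset J.$$
Hence $u(I)$ has a finite limit $U(s)$ as an arc $I\ni s$ shrinks to $s$, and $U$
is $\alpha_0$-H\"older. This means that $\phi$ is differentiable, with
$\phi'=\exp(U\circ X^{-1})$. Since $X^{-1}$ is $\gamma$-H\"older, $\phi$ is a
$C^{1+\alpha}$ diffeomorphism with $\alpha=\alpha_0\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:conv}]
We return to the original maps $f$ and $g$, to which Lemma~\ref{lem:qs} and
Theorem~\ref{th:rig} apply. It suffices to consider large $n$. Put
$J_n=I_n\cup I_{n+1}$. Since $|X^{-1}(J_n)|\le C2^{-n/2}$, we have
$|J_n|\le C_*2^{-\gamma n/2}$. On $J_n$,
$$\phi(x)=\phi'(0)\,x\,\big(1+O(|J_n|^\alpha)\big).$$

The ratios $|I_n|/|I_{n+1}|$ for $f$ and $g$ are bounded away from $0$ and
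$\infty$, so they differ by at most $C_*|J_n|^\alpha$. After the linear
rescalings, the maps $N_f$ and $N_g$ depend smoothly on these ratios. Therefore
$N_g\circ\phi\circ N_f^{-1}$ is within $C_*|J_n|^\alpha$ of the identity on
$[-1,1]$. This map fixes $-1$, $0$ and $1$, and it conjugates the two normalized
pairs.

Each branch of the normalized pair of $f$ is conjugate to a translation by
$N_f\circ X$. By \eqref{eq:qs}, it is therefore $\gamma^2$-H\"older with a
universal constant. It follows that
$$\dist_{C^0}(\cR^nf,\cR^ng)\le C_*|J_n|^{\alpha\gamma^2}\le C_*\lambda^n,$$
where $\lambda=2^{-\alpha\gamma^3/2}$ depends only on $B$ and $D$.
\end{proof}

\end{document}
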